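\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\pa}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\osc}{\operatorname{osc}}

\title[Regularity of flat sides]{Regularity of flat sides for Gauss curvature flows and the $L_p$ Minkowski problem}
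\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study flat sides under the anisotropic $\alpha$-Gauss curvature flow in $\R^{n+1}$ for $\alpha>\frac1n$, starting from an arbitrary convex body. We prove that the boundary of a flat side is smooth in space and time, and has positive curvature, wherever it has left its initial position. We also find its law of motion and the exact profile of the hypersurface next to it. Such results were known for initial data which are already regular and nondegenerate at the interface. In particular, every face of a convex polytope in $\R^3$ becomes smooth immediately under the Gauss curvature flow and stays smooth until it shrinks to a point. As an application, we obtain the free boundary regularity of flat sides in the $L_p$ Minkowski problem for all $p\in(-n+1,1)$.
\end{abstract}

\maketitle

\section{Introduction}

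The Gauss curvature flow was proposed by Firey \cite{Fir74} as a model for a stone worn by impacts from all directions. Its final shape is round, by the work of Andrews \cite{And99} and Brendle--Choi--Daskalopoulos \cite{BCD17}. At earlier times the flow can be degenerate. Hamilton \cite{Ham94} discovered that a flat side of the stone survives for a positive time. Its boundary, called the \emph{interface}, is a free boundary, and the basic regularity question is whether the flow makes it smooth.

We study this question for the anisotropic $\alpha$-Gauss curvature flow
\begin{equation}\label{eq:flow}
\pa_t X=-f(\nu)K^\alpha\nu
\end{equation}
of convex hypersurfaces in $\R^{n+1}$, $n\ge2$. Here $\nu$ is the outward unit normal, $K$ is the Gauss curvature, and $f$ is a positive smooth function on $\bS^n$. Flat sides persist when $\alpha>\frac1n$.

\bigskip

The same free boundary appears in the $L_p$ Minkowski problem of Lutwak \cite{Lut93}. For $p<1$, one looks for a convex body $\Om$ containing the origin whose support function $h$ and surface area measure $S(\Om,\cdot)$ satisfy
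\begin{equation}\label{eq:MP}
h^{1-p}\,\mathrm dS(\Om,\cdot)=f\,\mathrm d\sigma\quad\text{on }\bS^n,
\end{equation}
where $\sigma$ is the spherical Lebesgue measure. Such bodies shrink homothetically under a flow \eqref{eq:flow} with $\alpha=\frac1{1-p}$. When $p>-n+1$, the origin may lie on $\pa\Om$; see \cite{BBC20,CW06}. Choi--Kim--Lee \cite{CKL} proved that $\pa\Om$ is of class $C^{1,1}$ if $p\le-n+2$. For each $p\in(-n+1,1)$, they also constructed a rotationally symmetric solution with smooth $f$ and a flat side. It leaves the flat side like the power $1+\frac1{n+p-1}$ of the distance. It is natural to ask whether general flat sides look like this example.

\bigskip

Let us recall what is known about the interface. For $n=2$ and $\alpha=1$, Daskalopoulos--Hamilton \cite{DH99} proved that it is smooth for a short time, and Daskalopoulos--Lee \cite{DL04} proved that it stays smooth until the flat side disappears. Kim--Lee--Rhee \cite{KLR13} treated other powers in $\R^3$, and Huang--Wang--Zhou \cite{HWZ} obtained the long time regularity for all $n$ and $\alpha>\frac1n$. In these works the flow is isotropic and the initial hypersurface is strictly convex away from its flat side. Moreover, the initial interface is assumed to be regular and uniformly convex, and the hypersurface is assumed to leave the flat side at one exact rate, in a weighted H\"older class. The estimates propagate these properties in time. They do not apply to a cube, to a half ball, or to a $C^\infty$ hypersurface with a flat side.

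For general convex bodies, Daskalopoulos--Savin \cite{DS12} proved $C^{1,\gamma}$ estimates for the hypersurface, and Chopp--Evans--Ishii \cite{CEI99} studied waiting times. To our knowledge, the smoothness of the interface for general initial data has remained open, even for the Gauss curvature flow in $\R^3$. For the porous medium equation, the corresponding theory for general data goes back to Caffarelli--V\'azquez--Wolanski \cite{CVW87} and Koch \cite{Koc99}.

\bigskip

In this paper, we remove all assumptions on the initial body. Let $\{\Om_t\}_{0\le t<T}$ be the viscosity solution to \eqref{eq:flow} starting from a convex body $\Om_0$, and suppose that $\Om_0$ has a flat side, that is, an $n$-dimensional face. We write points as $(z,z_{n+1})\in\R^n\times\R$ and choose coordinates so that $\Om_0\subset\{z_{n+1}\ge0\}$ and the flat side lies in $\{z_{n+1}=0\}$. We set
\[
\Ga_t=\{z\in\R^n:(z,0)\in\Om_t\},\qquad T_*=\sup\{t:\Ga_t\ne\emptyset\},\qquad m=n-\tfrac1\alpha .
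\]
The part of the interface which has moved is
\[
I=\{(z,t):0<t<T_*,\ z\in\pa\Ga_t\cap\inte\Ga_0\}.
\]

\begin{theorem}\label{thm:main}
Let $\alpha>\frac1n$, let $f$ be positive and smooth, and let $\Om_0$ be any convex body with a flat side $\Ga_0$.
\begin{enumerate}[\normalfont(i)]
\item The set $I$ is a $C^\infty$ hypersurface in $\R^n\times\R$. Its time slices are smooth and have positive principal curvatures.
\item There is a positive function $g\in C^\infty(I)$ with the following properties. Near each point of $I$, the hypersurface $\pa\Om_t$ is a graph $z_{n+1}=V(z,t)$, and
\begin{equation}\label{eq:profile}
V=\tfrac m{m+1}(mg)^{\frac1m}d^{1+\frac1m}(1+o(1)),\qquad |DV|=(mgd)^{\frac1m}(1+o(1))
\end{equation}
as $d=\dist(z,\Ga_t)\to0^+$, where $g$ is evaluated at the nearest point of $\Ga_t$. The interface moves inward with normal speed
\begin{equation}\label{eq:law}
f(-e_{n+1})(g\kappa)^\alpha,
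\end{equation}
where $\kappa$ is the Gauss curvature of $\pa\Ga_t$ in $\R^n$.
\item If $\frac1m$ is an integer, or if $f$ is constant and $\frac2m$ is an integer, then $V^{\frac m{m+1}}$ is $C^\infty$ on $\{V>0\}$ up to $I$.
\item If $\Ga_t\subset\inte\Ga_0$ for some $t<T_*$, then $\Ga_t$ shrinks to a point as $t\to T_*$.
\end{enumerate}
\end{theorem}

Part of the interface may wait before it starts to move. The next theorem gives two conditions which rule this out.

\begin{theorem}\label{thm:wait}
In the setting of Theorem~\ref{thm:main}, let $P\in\pa\Ga_0$. Then $P\notin\Ga_t$ for every $t>0$, provided that one of the following holds.
\begin{enumerate}[\normalfont(i)]
\item $\alpha\le\frac1{n-1}$, and $\Om_0$ has more than one supporting hyperplane at $(P,0)$.
\item $\Ga_0$ lies in a closed ball of $\R^n$ whose boundary contains $P$, and the points of $\Om_0$ satisfy
\[
z_{n+1}\dist(z,\Ga_0)^{-\frac{n+1}m}\to\infty\quad\text{as }\dist(z,\Ga_0)\to0^+.
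\]
\end{enumerate}
If this is so for every $P\in\pa\Ga_0$, then the whole interface is smooth and uniformly convex for all $0<t<T_*$, and it shrinks to a point.
\end{theorem}

For the $L_p$ Minkowski problem, we show that the example in \cite{CKL} describes the general behavior.

\begin{theorem}\label{thm:MP}
Let $p\in(-n+1,1)$, let $f$ be positive and smooth, and let $\Om$ be a solution to \eqref{eq:MP} with a flat side $\Ga$. Then $\Ga$ contains the origin. Let $P$ be a point of the relative boundary $\pa\Ga$ such that the segment $[0,P]$ is not contained in $\pa\Ga$. Then $\pa\Ga$ is smooth with positive principal curvatures near $P$, and $\pa\Om$ has the profile \eqref{eq:profile} there with $m=n+p-1$. In particular, if the origin is in the relative interior of $\Ga$, then $\pa\Ga$ is smooth and uniformly convex.
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item Theorem~\ref{thm:wait} (i) applies to every face of every convex polytope if $\frac1n<\alpha\le\frac1{n-1}$. This includes the Gauss curvature flow in $\R^3$. Theorem~\ref{thm:wait} (ii) applies to the half ball for all $\alpha>\frac1n$. It also applies to uniformly convex flat sides with the profile $d^{1+1/m}$, which is the case considered in \cite{DH99,DL04,HWZ}.
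\item By \eqref{eq:profile}, the hypersurface is not of class $C^{k,\gamma}$ at a moving interface when $k+\gamma>1+\frac1m$. Theorem~\ref{thm:main} (iii) includes the Gauss curvature flow in $\R^3$ and $\R^4$.
\item The theorems are local, so $\Om_0$ may have any number of flat sides, edges and vertices. We do not address the part of the interface which is still waiting, faces of dimension less than $n$, or the shape of $\Ga_t$ as it collapses. Weak solutions with flat sides also occur among translators \cite{CDL21} and ancient flows \cite{CCN}.
\end{enumerate}
\end{remark}

\bigskip

The main difficulty is to produce nondegeneracy at the interface when the initial body has none. Our starting point is the following estimate for the support function $h$. It is a counterpart, for all $\alpha>0$, of the bound on $tK^\alpha/\lambda_{\min}$ which is the key step in \cite{CKL}.

\begin{theorem}\label{thm:radii}
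Let $\alpha>0$, and let $\{\Om_t\}_{0\le t<T}$ be a viscosity solution to \eqref{eq:flow}. On the open set where $h(\nu,t)<h(\nu,0)$, the function $h$ is smooth and the principal radii of curvature are positive. If $t\le t_+<T$, then the largest of them satisfies
\begin{equation}\label{eq:radii}
\big(h(\nu,0)-h(\nu,t)\big)\,r_{\max}(\nu,t)\le C,
\end{equation}
where $C$ depends only on $n$, $\alpha$, $\|\log f\|_{C^2}$, $\diam\Om_0$, and the inradius of $\Om_{t_+}$.
\end{theorem}

The proof is a Pogorelov type computation; see \cite{GH98} for the parabolic version, and \cite{CCD24} for the smoothness statement when $\alpha=1$ and $f=1$. The estimate bounds the curvature of the interface from below. The main new step is the estimate in the opposite direction, Proposition~\ref{prop:grad}. It is a maximum principle for the height of the hypersurface, which is localized in the position of the point rather than in its normal. Together, the two estimates make the equation uniformly parabolic with a singular drift. We then show that the singular term is itself H\"older continuous, so that the classical theory for concave equations applies across the interface.

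The use of a pair of dual estimates follows Savin's work \cite{Sav05} on the Monge--Amp\`ere obstacle problem. The singular equation \eqref{eq:sing}, and the idea of first proving the continuity of its first order term, come from Huang--Tang--Wang \cite{HTW24} and \cite{HWZ}. Linear estimates like those in Section~\ref{sec:linear} appear in \cite{DH99,DL03}. We include short proofs in the form that we need.

\bigskip

The paper is organized as follows. Section~\ref{sec:prelim} collects known facts about the flow. In Section~\ref{sec:radii}, we prove Theorem~\ref{thm:radii}. Section~\ref{sec:nondeg} establishes the nondegeneracy at the interface, and Section~\ref{sec:linear} contains the linear theory. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof}, and Theorems~\ref{thm:wait} and~\ref{thm:MP} in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Anisotropic $\alpha$-Gauss curvature flow}

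A family $\{\Om_t\}$ of convex bodies is a \emph{viscosity solution} to \eqref{eq:flow} if every smooth strictly convex solution which starts inside $\Om_0$ stays inside $\Om_t$, and every one which starts by enclosing $\Om_0$ continues to enclose $\Om_t$. The \emph{support function} is
\[
h(\xi,t)=\max_{X\in\Om_t}\langle X,\xi\rangle,\qquad \xi\in\R^{n+1}.
\]

\begin{thmx}[Andrews \cite{And00}]\label{thm:exist}
Every convex body $\Om_0$ has a unique viscosity solution $\{\Om_t\}_{0\le t<T}$, which shrinks to a point as $t\to T$. It is the limit, locally uniformly on $[0,T)$, of smooth strictly convex solutions. If $\alpha>\frac1n$ and $\Om_0$ has a flat side, then $T_*>0$.
\end{thmx}

\begin{thmx}[Harnack inequality, Chow \cite{Cho91}, Andrews \cite{And94}]\label{thm:Harnack}
Let $\beta=\frac1{n\alpha+1}$. For a smooth strictly convex solution, $t^{1-\beta}|h_t(\xi,t)|$ is nondecreasing in $t$.
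\end{thmx}

\begin{thmx}[Choi--Kim--Lee {\cite[Theorem 5.1]{CKL}}]\label{thm:CKL}
If $\alpha\le\frac1{n-1}$, then $\pa\Om_t$ is of class $C^{1,1}$ for all small $t>0$.
\end{thmx}

Theorem~\ref{thm:Harnack} says that $h$ is a concave function of $t^\beta$, and this passes to viscosity solutions. Hence, for $0<t<t'<T$,
\begin{equation}\label{eq:speed}
\frac\beta t\big(h(\xi,0)-h(\xi,t)\big)\le-h_t(\xi,t)\le\frac{\beta t^{\beta-1}}{(t')^\beta-t^\beta}\big(h(\xi,t)-h(\xi,t')\big)
\end{equation}
wherever $h_t$ exists. Concavity also gives $\Om_t\supset(1-\mu)\Om_0+\mu\Om_{t'}$ with $\mu=(t/t')^\beta$. Therefore $\Ga_t$ has nonempty interior for every $t<T_*$.

\subsection{The equation in a chart}

Let $q=\frac1\alpha$, so that $m=n-q$. Let $\iota:\R^n\to\R^{n+1}$ be an isometry onto a tangent plane of $\bS^n$, and let $u(\cdot,t)=h(\iota(\cdot),t)$. Then \eqref{eq:flow} becomes
\begin{equation}\label{eq:chart}
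q\log(-u_t)+\log\det D^2u=\cG,\qquad \cG=q\log f(\iota/|\iota|)-(m+2)\log|\iota|.
\end{equation}
We denote the inverse of $D^2u$ by $(u^{ij})$. The linearized operator and the associated norm are
\[
Lw=\frac q{u_t}w_t+u^{ij}w_{ij},\qquad |\nabla w|^2=u^{ij}w_iw_j .
\]
We have $Lu=q+n$ and $Lu_i=\cG_i$. Since $u_t<0$, we have $Lw\le0$ at a point where $w$ attains its maximum over all nearby points at earlier or equal times.

We will also use the following standard fact. If $u$ is convex, and $0\le u\le\e$ and $\det D^2u\ge\mu$ on a convex set $S\subset\R^n$, then
\begin{equation}\label{eq:volume}
\mu|S|^2\le C_n\e^n .
\end{equation}
Indeed, the gradient image of half of the John ellipsoid of $S$ has measure at most $C_n\e^n/|S|$.

\subsection{Notations}

The letters $c$ and $C$ denote positive constants which may change from line to line. From Section~\ref{sec:nondeg} on, they may depend on the solution and on the point of $I$ under consideration. Balls $B_r(\cdot)$ are closed. H\"older spaces of functions of space and time are taken with respect to the parabolic distance.

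\section{Bound for the principal radii}\label{sec:radii}

\begin{lemma}\label{lem:Pog}
Let $u$ be a smooth solution to $q\log(-u_t)+\log\det D^2u=\cG$ on $D\times[t_-,t_+]$, where $D\subset\R^n$ is open, $D^2u>0$, and $\cG$ is independent of $t$. Let $\ell$ be an affine function on $\R^n$. Suppose that $S=\{u<\ell\}$ has compact closure in $D\times[t_-,t_+]$ and does not meet $\{t=t_-\}$. Then
\[
(\ell-u)|D^2u|\le C\quad\text{in }S,
\]
where $C$ depends only on $n$, $q$, and bounds for $\ell-u$, $D(\ell-u)$, $D\cG$, $D^2\cG$ in $S$.
\end{lemma}

\begin{proof}
We may assume that $\ell=0$. Let $\eta=-u$, and maximize $\log\eta+\log u_{ee}+\frac12|Du|^2$ over $S$ and over unit vectors $e$. At the maximum point, we choose coordinates so that $D^2u$ is diagonal and $e=e_1$. Then
\[
\frac{u_i}\eta=\frac{u_{11i}}{u_{11}}+u_iu_{ii},\qquad\text{and so}\qquad
\frac{u_i^2}{u_{ii}\eta^2}\le\frac{u_{11i}^2}{u_{ii}u_{11}^2}+\frac{2u_i^2}\eta .
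\]
Differentiating the equation twice gives $Lu_{11}\ge\cG_{11}+\sum_{i,j}u_{1ij}^2/(u_{ii}u_{jj})$. Hence
\[
L\log u_{11}\ge\frac{\cG_{11}}{u_{11}}+\sum_{i>1}\frac{u_{11i}^2}{u_{ii}u_{11}^2}.
\]
Moreover,
\[
L\log\eta=-\frac{q+n}\eta-\sum_i\frac{u_i^2}{u_{ii}\eta^2},\qquad L\big(\tfrac12|Du|^2\big)=\Delta u+Du\cdot D\cG .
\]
Adding these, we obtain at the maximum point
\[
0\ge u_{11}-C-\frac C{u_{11}}-\frac C\eta-\frac C{u_{11}\eta^2}.
\]
Multiplying by $u_{11}\eta^2$ shows that $\eta u_{11}\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radii}]
Suppose first that the solution is smooth and strictly convex. Fix $\nu$, and choose $Z\in\Om_0$ with $\langle Z,\nu\rangle=h(\nu,0)$. Let $B_r(Z_0)\subset\Om_{t_+}$. If $h(\xi,t)<\langle Z,\xi\rangle$ for some $t\le t_+$, then $\langle Z-Z_0,\xi\rangle>r|\xi|$. So we use the chart tangent to $\bS^n$ at $(Z-Z_0)/|Z-Z_0|$, and we put $\ell=\langle Z,\iota\rangle$. The set $\{u<\ell,\ t\le t_+\}$ lies in $\{|\iota|\le r^{-1}\diam\Om_0\}$, and it does not meet $\{t=0\}$ because $Z\in\Om_0$. Lemma~\ref{lem:Pog} now gives \eqref{eq:radii}.

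In general, we approximate by smooth solutions. On compact subsets of $\{h(\nu,t)<h(\nu,0)\}$, their speeds are bounded above and below by \eqref{eq:speed}. Their principal radii are bounded above by \eqref{eq:radii}, and then below by the equation. Thus \eqref{eq:chart} is uniformly parabolic, and it is concave in $(u_t,D^2u)$. By the Evans--Krylov and Schauder estimates \cite{Lie96}, the convergence is smooth on this set.
\end{proof}

By homogeneity, \eqref{eq:radii} implies that in every chart
\begin{equation}\label{eq:radii2}
\big(u(\cdot,0)-u(\cdot,t)\big)|D^2u(\cdot,t)|\le C\quad\text{on }\{u(\cdot,t)<u(\cdot,0)\}.
\end{equation}

\section{Nondegeneracy at the interface}\label{sec:nondeg}

We fix $(P,t_0)\in I$ and times $t_0<t_1<t_2<T_*$. After a translation and a rotation of $\R^n$, we may assume that
\[
P=0,\qquad B_{2\varrho}(0)\subset\Ga_0,\qquad B_{r_0}(-r_1e_n)\subset\Ga_{t_2}
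\]
for some $\varrho,r_0,r_1>0$. For $x\in\R^{n-1}$ and $y\in\R$, we define
\begin{equation}\label{eq:u}
u(x,y,t)=h\big((x,1,-y),t\big),\qquad \phi(x,t)=\max_{z\in\Ga_t}\langle z,(x,1)\rangle .
\end{equation}
The normal $-e_{n+1}$ of the flat side corresponds to $y=\infty$. Since $z_{n+1}\ge0$ on $\Om_t$, the function $u$ decreases to $\phi$ as $y\to\infty$. The limit $\phi$ is convex in $x$ and concave in $t^\beta$, so it is continuous for $0<t<T_*$. By Dini's theorem, the convergence is locally uniform. Moreover,
\begin{equation}\label{eq:coercive}
u\ge\phi\ge r_0|x|-r_1\quad\text{for }t\le t_2,\qquad u(\cdot,\cdot,0)\ge2\varrho .
\end{equation}
Every outward normal of $\Ga_{t_0}$ at $0$ has a positive $e_n$-component. Hence $\phi(\cdot,t_0)\ge0$ vanishes at some point $x_0$.

For $y>0$, the right-hand side of \eqref{eq:chart} has the form
\begin{equation}\label{eq:G}
\cG=G(x,y^{-1})-(m+2)\log y,
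\end{equation}
where $G(x,r)$ is smooth up to $r=0$ and $G(x,0)=q\log f(-e_{n+1})$.

Let $\cU=\{u<\varrho,\ \frac12t_0<t<t_1\}$. By Theorem~\ref{thm:radii}, $u$ is smooth in $\cU$. By \eqref{eq:coercive}, \eqref{eq:speed} with $t'=t_2$, and \eqref{eq:radii2}, we have
\begin{equation}\label{eq:basic}
|x|\le C,\qquad c\le-u_t\le C,\qquad 0<D^2u\le C\qquad\text{in }\cU .
\end{equation}
Consequently,
\begin{equation}\label{eq:det}
c\le y^{m+2}\det D^2u\le C\qquad\text{in }\cU\cap\{y\ge1\}.
\end{equation}

We localize further by means of $D_xu$, which is part of the position vector. Choose $y_0\ge1$ and $\tau>0$ such that $[t_0-\tau,t_0+\tau]\subset(\frac12t_0,t_1)$ and $u(x_0,y,t)\le\frac14\varrho$ for $y\ge y_0$ and $|t-t_0|\le\tau$. For such $y,t$ and for $|\omega|\le2\delta\le\frac12r_0$, the function $x\mapsto u-\omega\cdot x$ attains its minimum. At a minimum point,
\[
r_0|x|-r_1\le u\le\tfrac14\varrho+2\delta|x-x_0| .
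\]
We fix $\delta$ so small that this forces $u\le\frac12\varrho$. Then the minimum point belongs to $\cU$ and is unique. Hence, for each fixed $y$ and $t$, the map $D_xu$ is a diffeomorphism from the corresponding slice of
\[
\cR=\{(x,y,t)\in\cU:\ |D_xu|\le2\delta,\ y\ge y_0,\ |t-t_0|\le\tau\}
\]
onto $B_{2\delta}(0)$. The sets $\cR\cap\{y\le Y\}$ are compact. Also, $u_y<0$ in $\cR$, because $u_y\le0$ and $u_{yy}>0$.

Note that $-u_y$ is the height $z_{n+1}$ of the point of $\pa\Om_t$ with normal $(x,1,-y)$. We first show that it decays at some rate.

\begin{lemma}\label{lem:decay}
We have $-u_y\le Cy^{-1-\frac mn}$ in $\cR\cap\{y\ge2y_0\}$.
\end{lemma}

\begin{proof}
Fix $t$, and let $w(\omega,y)=\max_x(\omega\cdot x-u)$ for $|\omega|\le2\delta$ and $y\ge y_0$. This function is bounded, and at the maximum point
\[
D_\omega w=x,\qquad w_y=-u_y,\qquad w_{yy}=-\frac{\det D^2u}{\det D_x^2u}.
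\]
In particular, $w_y$ decreases to $0$ as $y\to\infty$. We integrate $w_{yy}$, change variables by $\mathrm d\omega=\det D^2_xu\,\mathrm dx$, and use \eqref{eq:det}. This gives
\[
\int_{B_{2\delta}}w_y(\omega,y)\,\mathrm d\omega\le Cy^{-m-1}.
\]
Therefore the nonnegative function $w(\cdot,y)-w(\cdot,\frac y2)$ has integral at most $Cy^{-m}$ over a fixed ball of $\R^{n-1}$. It is uniformly bounded and Lipschitz, so it is at most $Cy^{-m/n}$. By concavity, it is at least $\frac y2w_y(\cdot,y)$.
\end{proof}

We now improve this to the sharp rate. Let
\[
Q(\rho)=\{|x-x_0|<\rho,\ y>\rho^{-1},\ |t-t_0|<\rho\}.
\]

\begin{proposition}\label{prop:grad}
There is $\rho>0$ such that $Q(\rho)\subset\cR$ and $-u_y\le Cy^{-m-1}$ in $Q(\rho)$.
\end{proposition}

\begin{proof}
In this proof, the indices $k,l$ refer to the variables $x$ only. By \eqref{eq:G}, we can fix $y_1\ge2y_0$ so large that
\begin{equation}\label{eq:y1}
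-\cG_y\ge\frac{m+2}y-\frac C{y^2}\ge\frac{m+2}{y+y_1}\qquad\text{in }\cR\cap\{y\ge y_1\}.
\end{equation}
For $\e>0$ and a small constant $A>0$ to be chosen, we put
\[
v=-u_y-\e,\qquad Y=y+y_1,\qquad \eta=\delta^2-|D_xu|^2,\qquad \zeta=t-t_0+\tau,
\]
and we consider
\[
W=\log v+(m+1)\log Y+\Xi+2n\log\zeta,\qquad \Xi=2n\log\eta+\tfrac A2|x|^2,
\]
on the subset of $\cR\cap\{y\ge y_1\}$ where $v,\eta,\zeta>0$. By Lemma~\ref{lem:decay}, this set is bounded. If it is nonempty, then $W$ attains its maximum. We claim that the maximum is bounded independently of $\e$. This is clear if it is attained at $y=y_1$, so we assume that it is attained where $y>y_1$.

At the maximum point, $DW=0$ means that
\begin{equation}\label{eq:DW}
\frac{m+1}Y\,Dy=\frac{Du_y}v-D\Xi,\qquad\text{that is,}\qquad u_{ky}=v\,\Xi_k,\quad u_{yy}=v\Big(\frac{m+1}Y+\Xi_y\Big).
\end{equation}
Since $\Xi_y=-4n\eta^{-1}u_ku_{ky}$ and $\Xi_k=-4n\eta^{-1}u_{kl}u_l+Ax_k$, we find
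\[
\frac{\Xi_y}v=\frac{16n^2}{\eta^2}u_{kl}u_ku_l-\frac{4nA}\eta\,x_ku_k .
\]
Thus, \eqref{eq:basic} yields
\begin{equation}\label{eq:Xiy}
-\frac{C_1}\eta\le\frac{\Xi_y}v\le\frac C{\eta^2}.
\end{equation}
Next, we take the squared norm of the first identity in \eqref{eq:DW} with respect to $u^{ij}$:
\[
\frac{(m+1)^2}{Y^2}u^{yy}=\frac{u_{yy}}{v^2}-\frac{2\Xi_y}v+|\nabla\Xi|^2=\frac{m+1}{Yv}-\frac{\Xi_y}v+|\nabla\Xi|^2 .
\]
We have $L\log v=-\cG_y/v-u_{yy}/v^2$ and $L\log Y=-u^{yy}/Y^2$. Therefore,
\begin{align*}
L\big(\log v+(m+1)\log Y\big)&=\frac1v\Big(-\cG_y-\frac{m+2}Y\Big)-\frac m{m+1}\frac{\Xi_y}v-\frac{|\nabla\Xi|^2}{m+1}\\
&\ge-\frac C{\eta^2}-|\nabla\Xi|^2,
\end{align*}
where we used \eqref{eq:y1} and \eqref{eq:Xiy}.

The derivatives of the cutoff $\eta$ involve only $D^2_xu$, which is bounded. Namely,
\[
L\eta=-2u_k\cG_k-2\sum_ku_{kk}\ge-C,\qquad|\nabla\eta|^2=4u_{kl}u_ku_l\le C .
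\]
Hence
\[
L\Xi\ge A\sum_ku^{kk}-\frac C{\eta^2},\qquad|\nabla\Xi|^2\le2A^2|x|^2\sum_ku^{kk}+\frac C{\eta^2}.
\]
Also, $L\log\zeta\ge-C/\zeta$ by \eqref{eq:basic}. We choose $A$ so that $4A|x|^2\le1$ in $\cU$. Then $LW\le0$ implies
\begin{equation}\label{eq:trace}
\sum_ku^{kk}\le C(\eta\zeta)^{-2}.
\end{equation}

We distinguish two cases. Suppose first that $2C_1Yv\le\eta$. Then \eqref{eq:DW} and \eqref{eq:Xiy} give $u_{yy}\ge v/(2Y)$. By the formula for complementary minors and \eqref{eq:det},
\[
\det(u^{kl})=\frac{u_{yy}}{\det D^2u}\ge c\,vy^{m+1}.
\]
So \eqref{eq:trace} gives $vy^{m+1}\le C(\eta\zeta)^{-2(n-1)}$, and thus $W\le C$. Suppose next that $2C_1Yv>\eta$. Then $\eta\le Cyv\le Cy^{-m/n}$ by Lemma~\ref{lem:decay}. Hence $vy^{m+1}\eta^{2n}\le Cy^{-m}$, and again $W\le C$. This proves the claim.

Letting $\e\to0$, we obtain $-u_y\le Cy^{-m-1}$ at the points of $\cR$ where $|D_xu|\le\frac12\delta$, $y\ge y_1$ and $|t-t_0|\le\frac12\tau$. Finally, $u(\cdot,y,t)\to\phi(\cdot,t_0)$ locally uniformly as $(y,t)\to(\infty,t_0)$, and the limit has a zero minimum at $x_0$. So $Q(\rho)\subset\cU$ for small $\rho$. Since $D^2u\le C$ in $\cU$, it follows that $D_xu\to0$ as $(x,y,t)\to(x_0,\infty,t_0)$. This completes the proof.
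\end{proof}

\begin{proposition}\label{prop:Hess}
After decreasing $\rho$, we have in $Q(\rho)$
\begin{equation}\label{eq:Hess}
c\le\begin{pmatrix}D_x^2u&y^{1+\frac m2}D_xu_y\\ y^{1+\frac m2}(D_xu_y)^T&y^{m+2}u_{yy}\end{pmatrix}\le C,\qquad c\le-y^{m+1}u_y\le C .
\end{equation}
\end{proposition}

\begin{proof}
Let $(\bar x,\bar y,\bar t)\in Q(\rho/2)$ with $\bar y$ large, and let $\lambda=\bar y^{-m/2}$. We define
\[
\hat u(x,y,t)=\lambda^{-2}u(\bar x+\lambda x,\bar yy,\bar t+\lambda^2t)-\ell(x,y),
\]
where the affine function $\ell$ is chosen so that $\hat u$ and $D\hat u$ vanish at $(0,1,0)$. This function is defined on $D=\{|x|<\frac\rho{2\lambda},\ \frac12<y<2\}$ for $-\frac\rho{2\lambda^2}<t\le0$, and it satisfies
\[
q\log(-\hat u_t)+\log\det D^2\hat u=G\big(\bar x+\lambda x,(\bar yy)^{-1}\big)-(m+2)\log y .
\]
The right-hand side is bounded in $C^2$. By \eqref{eq:basic} and Proposition~\ref{prop:grad},
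\[
c\le-\hat u_t\le C,\qquad D_x^2\hat u\le C,\qquad|\hat u_y|\le C .
\]
In particular, $0\le\hat u(x,y,0)\le C(|x|^2+|y-1|)$.

Let $S=\{(x,y)\in D:\hat u(x,y,0)\le\e\}$. This convex set has volume at most $C\e^{n/2}$ by \eqref{eq:volume}, and it contains $\{|x|\le c\sqrt\e,\ y=1\}$. Hence $|y-1|\le C\sqrt\e$ on $S$. We fix $\e$ so small that $|y-1|\le\frac14$ on $S$. Since $S$ also contains a ball of radius $c\e$, its diameter is bounded independently of $\bar y$. So $S$ is a compact subset of $D$ when $\bar y$ is large, and
\[
\{\hat u<\e,\ t\le0\}\subset S\times[-C\e,0].
\]
The function $\hat u$ is bounded on a fixed neighborhood of this set, so $D\hat u$ is bounded on it by convexity. Lemma~\ref{lem:Pog} gives $D^2\hat u(0,1,0)\le C$, and the equation then gives $D^2\hat u(0,1,0)\ge c$. This is the first estimate in \eqref{eq:Hess}. The second follows by integrating $u_{yy}$ from $y$ to $\infty$.
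\end{proof}

\section{Linear equations with a singular drift}\label{sec:linear}

In this section, the space variables are $(x,s)\in\R^{n-1}\times(0,\infty)$. We write
\[
Q_r=\{|x|<r,\ 0<s<r,\ -r^2<t\le0\},
\]
and $Q_r(X)$ denotes its translate by a point $X$ of $\{s=0\}$. We consider operators
\begin{equation}\label{eq:P}
\cP w=-w_t+A^{ij}w_{ij}+\frac Bsw_s,\qquad \Lambda^{-1}\le(A^{ij})\le\Lambda,\qquad A^{ss}\le B\le\Lambda .
\end{equation}
The coefficients and the solutions are assumed to be smooth in $\{s>0\}$. No condition is imposed on $\{s=0\}$.

\begin{lemma}\label{lem:Holder}
Let $\epsilon\in(0,1)$, and suppose that $|w|\le\Lambda$ and $|\cP w|\le\Lambda(|Dw|^2+s^{\epsilon-2})$ in $Q_1$. Then $\|w\|_{C^{\gamma_0}(Q_{1/2})}\le C$, where $\gamma_0\in(0,1)$ and $C$ depend only on $n$, $\Lambda$, $\epsilon$.
\end{lemma}

\begin{proof}
We first prove a growth estimate. Let $W\ge0$ satisfy $\cP W\le0$ in $Q_1$, and suppose that $W\ge1$ on at least half of
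\[
Q^-=\{|x|<\tfrac12,\ \tfrac14<s<\tfrac12,\ -\tfrac34<t<-\tfrac58\}.
\]
We claim that $W\ge c$ in $Q_{1/4}$. Choose $s_0=s_0(n,\Lambda)\in(0,\frac14)$ so small that
\[
\chi=\frac12+\frac{s^2}{2s_0^2}-2|x|^2+2t
\]
satisfies $\cP\chi\ge0$. The drift is bounded away from $\{s=0\}$. So the weak Harnack inequality of Krylov--Safonov \cite{Lie96} gives $W\ge c$ where $|x|\le\frac34$, $s_0\le s\le\frac12$ and $t\ge-\frac12$. In the region $\{|x|<\frac34,\ 0<s<s_0,\ t>-\frac12\}$, we have $\chi\le1$, and $\chi\le0$ on $\{|x|=\frac34\}$ and on $\{t=-\frac12\}$. Moreover,
\[
\cP\log s=(B-A^{ss})s^{-2}\ge0 .
\]
The comparison principle gives $W\ge c\chi+\e\log s$ in this region for every $\e>0$. Since $\chi\ge\frac14$ in $Q_{1/4}$, the claim follows.

Now we fix $\mu$ so large that $\cP e^{\pm\mu w}\ge-Cs^{\epsilon-2}$, and we note that $\cP s^\epsilon\ge\epsilon^2A^{ss}s^{\epsilon-2}$. Hence the two functions
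\[
\sup_{Q_r(X)}e^{\pm\mu w}-e^{\pm\mu w}+C(r^\epsilon-s^\epsilon)
\]
are nonnegative supersolutions in $Q_r(X)$. One of them is at least $c\osc_{Q_r(X)}w$ on half of the rescaled copy of $Q^-$. The conditions \eqref{eq:P} are invariant under parabolic scaling, so the claim yields
\[
\osc_{Q_{r/4}(X)}w\le(1-c)\osc_{Q_r(X)}w+Cr^\epsilon .
\]
On a cylinder of radius $r$ at distance at least $r$ from $\{s=0\}$, the drift is at most $\Lambda/r$. There the same inequality follows directly from the weak Harnack inequality. Iterating the two inequalities proves the lemma.
\end{proof}

\begin{lemma}\label{lem:Schauder}
Let $B=bA^{ss}$ for a constant $b>1$, and let $0<\gamma<\gamma_0$. Suppose that $A^{ij}\in C^\gamma(Q_1)$ and that $A^{sk}=0$ on $\{s=0\}$ for all $x$-directions $k$. If $w$ is bounded and $F=\cP w\in C^\gamma(Q_1)$, then $w_t$, $D^2w$ and $w_s/s$ belong to $C^\gamma(Q_{1/2})$.
\end{lemma}

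\begin{proof}
We call a polynomial \emph{admissible} if it has parabolic degree at most two and is even in $s$.

Suppose first that $A$ is constant, $F=0$ and $|w|\le1$. We apply Lemma~\ref{lem:Holder} repeatedly to difference quotients in $x$ and $t$, as in \cite[Section 5.3]{CC95}. This shows that all derivatives of $w$ in these variables are bounded in $C^{\gamma_0}(Q_{1/2})$. The equation reads
\[
(s^bw_s)_s=s^bH,\qquad H=(w_t-A^{kl}w_{kl})/A^{ss}\in C^{\gamma_0}.
\]
Since $w$ is bounded and $b>1$, we get $w_s=s^{-b}\int_0^s\sigma^bH\,\mathrm d\sigma$. Hence there is an admissible polynomial $\pi$, with bounded coefficients, such that
\begin{equation}\label{eq:model}
\cP\pi=0,\qquad|w-\pi|\le Cr^{2+\gamma_0}\quad\text{in }Q_r .
\end{equation}

Next, fix $r_*$ with $Cr_*^{2+\gamma_0}\le\frac12r_*^{2+\gamma}$, and let $\cP_X$ be the operator with $A$ frozen at $X\in\{s=0\}$. There is $\e>0$ with the following property. If $|w|\le1$, $|F|\le\e$ and $|A-A(0)|\le\e$ in $Q_1$, then there is an admissible polynomial $\pi$, with bounded coefficients, such that
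\[
\cP_0\pi=0,\qquad|w-\pi|\le r_*^{2+\gamma}\quad\text{in }Q_{r_*}.
\]
Indeed, by Lemma~\ref{lem:Holder}, a sequence of counterexamples with $\e\to0$ would subconverge uniformly on smaller cylinders. The limit is a bounded viscosity solution, hence a smooth solution, of a constant coefficient equation in $\{s>0\}$. This contradicts \eqref{eq:model}.

For an admissible polynomial $\pi$, the quantities $D^2\pi$ and $\pi_s/s$ are constant. Thus $|(\cP-\cP_X)\pi|\le C|D^2\pi|r^\gamma$ in $Q_r(X)$. We can therefore iterate the previous step in the usual way \cite[Chapter 8]{CC95}, after an initial rescaling. At each point $X\in\{s=0\}$ of a slightly smaller cylinder, we obtain an admissible polynomial $\pi_X$ with
\[
\cP_X\pi_X=F(X),\qquad|w-\pi_X|\le Cr^{2+\gamma}\quad\text{in }Q_r(X).
\]
Comparing these expansions at two points shows that $\pa_t\pi_X$ and $D^2\pi_X$ are $C^\gamma$ functions of $X$.

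Finally, we apply the interior Schauder estimate to $w-\pi_X$ on the cylinder of radius $s/2$ centered at height $s$ above $X$. On a smaller concentric cylinder, $w_t$, $D^2w$ and $w_s/s$ differ from the corresponding constants for $\pi_X$ by at most $Cs^\gamma$, and their $C^\gamma$ seminorms are bounded. This proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We continue with the setting of Section~\ref{sec:nondeg}. We replace $y$ by a new variable $s$, and we put
\[
s=\tfrac2my^{-\frac m2},\qquad b=1+\tfrac2m,\qquad\psi=\frac{u_s}s=-\tfrac m2y^{m+1}u_y .
\]
Then $y^{1+\frac m2}D_xu_y=-D_xu_s$ and $y^{m+2}u_{yy}=u_{ss}+b\psi$. From now on, $D$ denotes differentiation in $(x,s)$. By \eqref{eq:G}, the equation \eqref{eq:chart} becomes
\begin{equation}\label{eq:sing}
q\log(-u_t)+\log\det\cM[u]=\tilde G,\qquad\cM[u]=D^2u+b\frac{u_s}s\,e_s\otimes e_s,
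\end{equation}
where $\tilde G(x,s)=G(x,(ms/2)^{2/m})$. Let $\epsilon=\min\{\frac12,\frac2m\}$. All $x$-derivatives of $\tilde G$ are of class $C^\epsilon$, and $|\tilde G_s|\le Cs^{\epsilon-1}$. By \eqref{eq:basic} and Proposition~\ref{prop:Hess},
\begin{equation}\label{eq:unif}
c\le-u_t\le C,\qquad c\le\cM[u]\le C,\qquad c\le\psi\le C
\end{equation}
for $(x,s,t)$ near $(x_0,0,t_0)$ with $s>0$. We call derivatives in $x$ and $t$ \emph{tangential}.

\begin{proposition}\label{prop:smooth}
Near $(x_0,0,t_0)$, all tangential derivatives of $u$, $\psi$ and $\cM[u]$ are H\"older continuous up to $\{s=0\}$.
\end{proposition}

\begin{proof}
We shrink the neighborhood of $(x_0,0,t_0)$ and decrease the exponent $\gamma$ without further mention. Let $A=-q^{-1}u_t\,\cM[u]^{-1}$, and let $\cP$ be the operator \eqref{eq:P} with $B=bA^{ss}$. Up to a positive factor, $\cP$ is the linearization of \eqref{eq:sing}. Since $\cP u_t=0$, Lemma~\ref{lem:Holder} gives $u_t\in C^\gamma$.

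Next, we differentiate \eqref{eq:sing} in $s$, substitute $u_s=s\psi$, and divide by $s$. This gives
\[
-\psi_t+A^{ij}\psi_{ij}+\frac{(b+2)A^{ss}}s\psi_s=-\frac2sA^{sk}\psi_k-\frac{u_t}q\frac{\tilde G_s}s,
\]
where $k$ runs over the $x$-directions. The first term on the right looks like a singular tangential drift. However, the mixed entries of $\cM[u]$ are $D_xu_s=sD_x\psi$, so $|A^{sk}|\le Cs|D_x\psi|$ by \eqref{eq:unif}. Hence the right-hand side is bounded by $C(|D\psi|^2+s^{\epsilon-2})$, and Lemma~\ref{lem:Holder} gives $\psi\in C^\gamma$.

We extend $u$ and $\psi$ evenly in $s$. By \eqref{eq:unif}, $D^2u$ is bounded and $u_s\to0$ as $s\to0$. So $u(\cdot,t)$ is of class $C^{1,1}$ across $\{s=0\}$. It satisfies
\[
\log\det\big(D^2u+b\psi\,e_s\otimes e_s\big)=\tilde G-q\log(-u_t)
\]
almost everywhere, and hence in the viscosity sense. We now regard $\psi$ and the right-hand side as given H\"older continuous functions. In view of \eqref{eq:unif}, we may replace $\log\det$ by a concave uniformly elliptic function which agrees with it on the relevant matrices. Then \cite[Theorems 6.6 and 8.1]{CC95} show that $u(\cdot,t)$ is bounded in $C^{2,\gamma}$, uniformly in $t$. Since $u_t$ is bounded, interpolation shows that $D^2u$ is also H\"older continuous in $t$. Thus $A\in C^\gamma$. Moreover, $A^{sk}=0$ on $\{s=0\}$, because $u$ is even in $s$. So Lemma~\ref{lem:Schauder} applies to $\cP$.

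Finally, we argue by induction. Suppose that $\pa_t\pa'u$, $D^2\pa'u$ and $\pa'\psi$ are in $C^\gamma$ for all tangential derivatives $\pa'$ of order less than $j$. Let $\pa$ be a tangential derivative of order $j$. Then $\pa u$ is bounded. Differentiating \eqref{eq:sing} shows that $\cP(\pa u)$ is a polynomial in $\pa\tilde G$, $u_t^{-1}$, $\cM[u]^{-1}$, and the quantities just listed. Hence $\cP(\pa u)\in C^\gamma$, and Lemma~\ref{lem:Schauder} completes the induction step.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) By Proposition~\ref{prop:smooth}, the functions $\phi=u|_{s=0}$ and $\psi_0=\psi|_{s=0}$ are smooth near $(x_0,t_0)$. On $\{s=0\}$, the matrix $\cM[u]$ is block diagonal with blocks $D^2\phi$ and $(1+b)\psi_0$. Thus $D^2\phi>0$, $\psi_0>0$, and
\begin{equation}\label{eq:bdry}
(-\phi_t)^q(1+b)\psi_0\det D^2\phi=f(-e_{n+1})^q .
\end{equation}
The point of $\pa\Ga_t$ with normal $(x,1)$ is $z_0(x,t)=(D\phi,\phi-x\cdot D\phi)$. Since $D\phi(\cdot,t)$ is a local diffeomorphism, $(x,t)\mapsto(z_0,t)$ parametrizes a neighborhood of $(P,t_0)$ in $I$. This proves (i).

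\medskip

(ii) The point of $\pa\Om_t$ with normal $(x,1,-y)$ is $(z,V)$, where
\begin{equation}\label{eq:param}
z=\big(D_xu,\ u-x\cdot D_xu+\tfrac m2s^2\psi\big),\qquad V=-u_y=\tfrac m2s^2\psi\,y^{-1}.
\end{equation}
We check that these points cover the part of the hypersurface near $(P,0)$ which lies outside the flat side. By (i), $\Ga_{t_0}$ has only the normal direction $(x_0,1)$ at $P$, and $u(x_0,y,t_0)>0$ for all finite $y$. So $-e_{n+1}$ is the only unit normal of $\Om_{t_0}$ at $(P,0)$. Hence the nearby hypersurfaces are graphs, and their normals $(\xi,-1)$ satisfy $\xi\to0$ as $(z,t)\to(P,t_0)$. Also $\langle z,\xi\rangle\ge\max_{z'\in\Ga_t}\langle z',\xi\rangle$, so the direction of $\xi$ tends to that of $(x_0,1)$, as required.

Let $\lambda=|(x,1)|$. By Proposition~\ref{prop:smooth}, we have $z-z_0=O(s^2)$ and
\[
\langle z-z_0,(x,1)\rangle=u-\phi+\tfrac m2s^2\psi=\tfrac{m+1}2\psi_0s^2(1+o(1)).
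\]
Therefore,
\[
\lambda d=\tfrac{m+1}2\psi_0s^2(1+o(1)),\qquad s^2=\tfrac4{m^2}y^{-m},\qquad|DV|=\lambda y^{-1}.
\]
Together with \eqref{eq:param}, this gives \eqref{eq:profile} with
\[
g=\frac{\lambda^{m+1}}{(1+b)\psi_0}.
\]
The inward normal speed of the interface is $-\phi_t/\lambda$, and its Gauss curvature is $\kappa=(\lambda^{n+1}\det D^2\phi)^{-1}$. Since $q+m=n$, the identity \eqref{eq:bdry} is the same as \eqref{eq:law}.

\medskip

(iii) Under either assumption, $\tilde G$ is a smooth function of $x$ and $\varsigma=s^2$. Let $\mathcal C^j$ be the class of functions whose tangential derivatives are all $j$ times continuously differentiable in $\varsigma$, up to $\varsigma=0$. Let $\Phi=\cM[u]_{ss}=2\varsigma\psi_\varsigma+(1+b)\psi$. Then $\Phi\in\mathcal C^0$, and
\[
\psi=\int_0^1\sigma^b\Phi(x,\sigma^2\varsigma,t)\,\mathrm d\sigma,\qquad
\Phi=\varsigma\big\langle(D_x^2u)^{-1}D_x\psi,D_x\psi\big\rangle+\frac{e^{\tilde G}}{(-u_t)^q\det D_x^2u},
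\]
where the second identity is \eqref{eq:sing}. Suppose that $\Phi\in\mathcal C^j$. Then $\psi$ and $\varsigma\psi_\varsigma$ are in $\mathcal C^j$. It follows that $u\in\mathcal C^{j+1}$, because $u_\varsigma=\frac12\psi$, and that $\varsigma\psi_k\psi_l\in\mathcal C^{j+1}$. Hence $\Phi\in\mathcal C^{j+1}$. So $u$ and $\psi$ are smooth functions of $(x,\varsigma,t)$ up to $\varsigma=0$.

By the computation in (ii), the map $(x,\varsigma,t)\mapsto(z,t)$ is a local diffeomorphism up to $\varsigma=0$. By \eqref{eq:param}, $V^{\frac m{m+1}}$ is a constant multiple of $\varsigma\psi^{\frac m{m+1}}$. This proves (iii).

\medskip

(iv) If $T_*=T$, the claim follows from Theorem~\ref{thm:exist}. Otherwise, $\Om_{T_*}$ is a convex body, and $\Ga_t$ decreases to $\Ga_{T_*}\subset\inte\Ga_0$. The set $\Ga_{T_*}$ has empty interior, since otherwise it would persist beyond $T_*$ by Theorem~\ref{thm:exist}. For $\xi\in\R^n$ with $\frac12\le|\xi|\le2$ and for large $y$, we have
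\[
h((\xi,-y),0)-h((\xi,-y),T_*)\ge c .
\]
Thus $D^2_\xi h((\xi,-y),T_*)\le C$ by \eqref{eq:radii2}. Letting $y\to\infty$, we see that the support function of $\Ga_{T_*}$ is differentiable away from the origin. So every face of $\Ga_{T_*}$ is a point. Since $\Ga_{T_*}$ lies in a hyperplane of $\R^n$, it is one of its own faces.
\end{proof}

\section{Proofs of Theorems~\ref{thm:wait} and~\ref{thm:MP}}\label{sec:appl}

\subsection{Absence of waiting time}

\begin{proof}[Proof of Theorem~\ref{thm:wait}]
Suppose that $P\in\Ga_{t'}$ for some $t'>0$. Then $P\in\Ga_t$ for all $t\le t'$.

In case (i), every supporting hyperplane of $\Om_0$ at $(P,0)$ also supports $\Om_t$ there. This contradicts Theorem~\ref{thm:CKL}.

In case (ii), we may assume that $P=0$ and that $e_n$ is the outward normal of the enclosing ball at $P$. We define $u$ by \eqref{eq:u}. For $|x|\le1$, we have
\[
u(x,y,0)\le C|x|^2+\max_{(z,z_{n+1})\in\Om_0}\big(2\dist(z,\Ga_0)-yz_{n+1}\big).
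\]
Since $\frac{n+1}m-1=\frac{1+q}m$, our assumption implies that the maximum is $o(y^{-\frac m{1+q}})$ as $y\to\infty$. So for large $Y$, there is a positive number $\e=o(Y^{-\frac m{1+q}})$ such that $u(\cdot,\cdot,0)\le\e$ on
\[
S=\{|x|\le c\sqrt\e,\ Y\le y\le2Y\}.
\]
Let $t=\frac12t'$. Since $0\in\Om_{t'}$, we have $0\le u(\cdot,\cdot,t')\le u(\cdot,\cdot,t)\le\e$ on $S$. By \eqref{eq:speed}, close smooth approximations of the solution satisfy $-u_t\le C\e$ on $S$ at time $t$. By \eqref{eq:chart}, they therefore satisfy $\det D^2u\ge c\e^{-q}Y^{-m-2}$ there. Now \eqref{eq:volume} gives
\[
\e^{-q}Y^{-m-2}\cdot\e^{n-1}Y^2\le C\e^n,\qquad\text{that is,}\qquad Y^{-m}\le C\e^{1+q}.
\]
This is impossible for large $Y$.

If every $P\in\pa\Ga_0$ satisfies (i) or (ii), then $\Ga_t\subset\inte\Ga_0$ for all $t>0$. The last assertion then follows from Theorem~\ref{thm:main}.
\end{proof}

\subsection{$L_p$ Minkowski problem}

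The next lemma is \cite[Lemma 5.2]{CKL} when $p\le-n+2$. A similar argument works for all $p<1$.

\begin{lemma}\label{lem:soliton}
Let $p<1$, let $\alpha=\frac1{1-p}$, and let $\Om$ be a solution to \eqref{eq:MP}. Then
\[
\Om_t=a(t)\Om,\qquad a(t)=\big(1-(n\alpha+1)t\big)^{\frac1{n\alpha+1}},
\]
is the viscosity solution to \eqref{eq:flow} with $f^\alpha$ in place of $f$.
\end{lemma}

\begin{proof}
Let $h$ be the support function of $\Om$. On $\{h>0\}$, it is an Aleksandrov solution to $\det(\nabla^2h+hI)=fh^{p-1}$, and hence a viscosity solution. Since $a'=-a^{-n\alpha}$, the function $a(t)h$ satisfies the flow equation on this set in the viscosity sense.

By scaling, it suffices to compare $\Om_t$ with smooth strictly convex solutions which start strictly inside or strictly outside $\Om$. We multiply the speed of an inner solution by $1+\e$ and that of an outer solution by $1-\e$, and we let $\e\to0$ at the end. Let $\tilde h$ be the support function of the modified solution. Suppose that $\tilde h$ touches $a(t)h$ for the first time at $(\nu,t)$. By the previous paragraph, we must have $h(\nu)=0$.

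For an inner solution, this is impossible, because $\tilde h(\nu,\cdot)$ is strictly decreasing and would be positive at earlier times. For an outer solution, we get
\[
0\le a(t)h\le\tilde h(\cdot,t)\le C\dist(\cdot,\nu)^2 .
\]
Then the cap $E$ of radius $r$ around $\nu$ satisfies $S(\Om,E)\le Cr^n$. So \eqref{eq:MP} gives $\int_Ef\,\mathrm d\sigma\le Cr^{n+2(1-p)}$, which is false for small $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MP}]
The measure $S(\Om,\cdot)$ has an atom at the normal of $\Ga$, while the right-hand side of \eqref{eq:MP} has none. So $h$ vanishes at this normal, and $\Ga$ contains the origin.

The condition $p>-n+1$ means that $\alpha=\frac1{1-p}>\frac1n$, and we have $m=n+p-1$. By Lemma~\ref{lem:soliton}, Theorem~\ref{thm:main} applies with $\Ga_t=a(t)\Ga$. If $[0,P]\not\subset\pa\Ga$, then $a(t)P$ lies in the relative interior of $\Ga$ for $t>0$. Hence $(a(t)P,t)\in I$. The conclusion follows from Theorem~\ref{thm:main} (i) and (ii), after scaling by $a(t)^{-1}$.
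\end{proof}

\end{document}
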